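\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Lb}{\underline L}
\newcommand{\Z}{\mathcal Z}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\dd}{\mathbf d}
\newcommand{\bl}{\bar\ell}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Soliton resolution for equivariant wave maps into general targets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove soliton resolution, through all times and with no size restriction, for smooth finite energy equivariant wave maps from $\R^{1+2}$ into a closed manifold with an isometric circle action. The target may be any homogeneous space, or any manifold on which the action has isolated fixed points. Earlier theorems of this kind concern scalar equations, so the result is new already for general $k$-equivariant maps into $\mathbb S^2$. The proof needs no classification or nondegeneracy of the bubbles. We describe the field far from the bubbles by finitely many characteristic numbers, and show that these numbers enter a localized monotonicity formula with a favourable sign.
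\end{abstract}

\section{Introduction}

\paragraph{Assumptions} Let $N\subset\R^d$ be a closed Riemannian manifold, isometrically embedded, and let $V\geq0$ be a smooth function on $N$. We study maps $\psi(t,r)\in N$, $r>0$, that solve
\[
 D_t\psi_t-D_r\psi_r-\frac1r\psi_r+\frac{\nabla V(\psi)}{r^2}=0, \qquad (WM)
\]
where $D$ is the covariant derivative. The points of $\Z=\{V=0\}$ are called vacua. Two assumptions are in force throughout.
\begin{itemize}
\item[(A1)] $\Z$ is a nonempty finite union of disjoint closed submanifolds. At each $p\in\Z$ the Hessian $H_p$ of $V$ has kernel $T_p\Z$, and its eigenvalues are squares of integers.
\item[(A2)] Every vector of $T_p\Z$ is the value at $p$ of a Killing field $Y$ with $YV=0$.
\end{itemize}

\paragraph{Equivariant wave maps} Suppose that the circle acts on $N$ by isometries, with generator $K$, and has a fixed point. Then $\phi(t,re^{i\theta})=e^{\theta K}\psi(t,r)$ is a wave map if and only if $\psi$ solves (WM) with $V=|K|^2/2$. Assumption (A1) is automatic, because $H_p=-(\nabla K)^2$ and $e^{2\pi\nabla K}=\mathrm{Id}$ at a fixed point. Assumption (A2) is empty if the fixed points are isolated. It also holds whenever $N$ is homogeneous: take any Killing field with the given value at $p$ and average it over the circle. Thus all circle actions with a fixed point on spheres, projective spaces, Grassmannians and compact Lie groups are covered.

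\paragraph{Topic of this work} The soliton resolution conjecture predicts that a solution splits asymptotically into rescaled harmonic maps and a regular or radiative part. If $N=\mathbb S^2$ and $\psi$ is confined to one great circle through the poles, then (WM) is a scalar equation. For such equations bubbling was found by Struwe \cite{struwe}, and resolution along one sequence of times was obtained in \cite{ckls,cote,jk}. Resolution through all times was proved by Duyckaerts-Kenig-Martel-Merle \cite{dkmm} in equivariance class one, and by Jendrej-Lawrie \cite{jl} in every class. These last two works are the closest to ours. Both use the explicit bubble, which is unique up to symmetries, and analyse the dynamics near sums of its rescalings.

A general equivariant map is not scalar. Its bubbles can rotate, and in other targets they are neither explicit nor known to be nondegenerate. To our knowledge, the available results in this setting are those that ignore the symmetry. They give a bubble along some sequence of times \cite{st}, a decomposition away from the light cone along some sequence of times for spheres \cite{grinis}, and the resolution for blow-up with energy close to that of one bubble \cite{djkm}.

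\paragraph{Regular solutions} We write
\[
 \dd\psi=\Big(\psi_t,\ \psi_r,\ \frac{\sqrt{2V(\psi)}}{r}\Big),\qquad e=\frac12|\dd\psi|^2,\qquad E(t;r_1,r_2)=\int_{r_1}^{r_2}e(t,r)\,r\,dr .
\]
A solution is \emph{regular} if it is smooth for $r>0$, has finite energy, and $e$ is locally bounded up to the axis $r=0$. Smooth finite energy equivariant wave maps give regular solutions.

\paragraph{Bubbles} A \emph{bubble} is a nonconstant static solution $Q(r)$ of finite energy. Let $\psi_n$ be a sequence of solutions, each evaluated at one time. We say that it \emph{resolves on $(0,\mu_n)$} if there are $J\geq0$, bubbles $Q_1,\dots,Q_J$ and scales $\lambda_n^1\ll\dots\ll\lambda_n^J\ll\mu_n$ such that
\begin{equation}\label{resolve}
 \int_0^{\mu_n}\Big|\dd\psi_n-\sum_{j=1}^J\dd\big[Q_j(\cdot/\lambda_n^j)\big]\Big|^2r\,dr\longrightarrow0 .
\end{equation}
We also require that $\psi_n(\lambda_n^j\,\cdot)\to Q_j$ locally uniformly, and that $Q_j(\infty)$ and $Q_{j+1}(0)$ lie in the same component of $\Z$.

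\paragraph{Non-radiative solutions} A solution defined for all $t\in\R$ is \emph{non-radiative} if $E(t;|t|+R,\infty)\to0$ as $t\to\pm\infty$, for every $R\in\R$. Li-Shen-Wang \cite{lsw} showed that, for radial 5D wave equations, the far field of such a solution is determined by two characteristic numbers. Time translation turns the pair $(\alpha,\beta)$ into $(\alpha,\beta+\alpha t)$. They deduced that solutions with precompact orbit are static. We start from this idea: a far field that does not radiate is a polynomial in time, and its coefficients determine it.

\paragraph{Goal of this work} In two space dimensions one of these polynomials is scale invariant. It carries the same energy on every dyadic scale, so it cannot be treated as a decaying error. We show that it nevertheless helps in the monotonicity formula. This leads to our main result.

\begin{theorem}\label{main}
Assume (A1) and (A2), and let $\psi$ be a regular solution of (WM) on $[0,T_+)$.
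\begin{itemize}
\item[(a)] Let $T_+<\infty$. Then every sequence $t_n\to T_+$ has a subsequence along which $\psi(t_n)$ resolves on $(0,T_+-t_n)$. Moreover, there is $\dd^*\in L^2(r\,dr)$ such that
\[
 \lim_{t\to T_+}\int_{T_+-t}^\infty|\dd\psi(t)-\dd^*|^2\,r\,dr=0 .
\]
\item[(b)] Let $T_+=\infty$. Then every sequence $t_n\to\infty$ has a subsequence along which $\psi(t_n)$ resolves on $(0,t_n/2)$. If $\Z$ is finite, or if the initial data equal a vacuum at rest for large $r$, there are $p\in\Z$ and $G\in L^2(\R;T_pN)$ such that
\[
 \lim_{t\to\infty}\int_{t/2}^\infty\big|r^{1/2}\dd\psi(t,r)-(G,-G,0)(t-r)\big|^2dr=0 .
\]
\item[(c)] If $\psi$ is regular for all $t\in\R$ and non-radiative, then it is static.
\end{itemize}
\end{theorem}

The core of the proof is a local statement in which the time is prescribed in advance.

\begin{theorem}\label{local}
Let $\psi_n$ be regular solutions on $[-1,1]\times(0,1]$ with $E_n(t;0,1)\leq E_0$. Assume that $\sup_{|t|\leq1}E_n(t;\delta,1)\to0$ for every $\delta>0$. Then, along a subsequence, $\psi_n(0)$ resolves on $(0,1)$.
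\end{theorem}

\begin{corollary}\label{sphere}
Let $\psi$ be the profile of a smooth finite energy $k$-equivariant wave map into $\mathbb S^2$, $k\geq1$. Let $Q^\pm_\theta(r)$ be the point with longitude $\theta$ and polar angle $2\arctan r^{\pm k}$. Put $\mu(t)=T_+-t$ if $T_+<\infty$, and $\mu(t)=t/2$ otherwise. There are $J\geq0$, alternating signs $\iota_j$, angles $\theta_j(t)$ and scales $\lambda_1(t)\ll\dots\ll\lambda_J(t)\ll\mu(t)$ such that
\[
 \lim_{t\to T_+}\int_0^{\mu(t)}\Big|\dd\psi(t)-\sum_{j=1}^J\dd\big[Q^{\iota_j}_{\theta_j(t)}(\cdot/\lambda_j(t))\big]\Big|^2r\,dr=0 .
\]
\end{corollary}

\begin{remark}
If $\Z$ is finite, the term $G$ in (b) represents a free wave. Its component in the eigenspace of $H_p$ with eigenvalue $k^2$ is the radiation field of a radial finite energy solution of the linear wave equation in $\R^{2k+2}$; see \cite{dkm}.
\end{remark}

\begin{remark}
We do not treat maps without symmetry, rough data, or targets for which (A2) fails. For a general target we do not claim that the bubbles are independent of the sequence $t_n$. For the nonradial semilinear equation such independence is known to fail \cite{chs}.
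\end{remark}

\begin{remark}
Besides \cite{lsw}, several known tools are used. The inequalities \eqref{trans2} and Lemma \ref{goursat} follow Christodoulou-Tahvildar-Zadeh and Shatah-Tahvildar-Zadeh \cite{ctz,stz}. The vector field in Lemma \ref{virial} is the standard one for wave maps \cite{grillakis,st}. The envelope $\bl$ imitates Tao's frequency envelopes \cite{tao}, and the linearization by compactness is in the spirit of Simon \cite{simon}. Scale invariant resonances are a familiar obstacle in even dimensions \cite{dkmm,cdkm}. Conservation laws of the target were used to control necks in \cite{grinis}. The new steps are Lemma \ref{sign} and Proposition \ref{neck}.
\end{remark}

\paragraph{Structure of this work} Section 2 collects energy identities. Section 3 introduces the characteristic numbers. Section 4 bounds the energy of a neck, that is, of a long range of scales on which the solution is small. Section 5 shows that all blow-up limits are static and proves the results above.

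\paragraph{Notations} Implicit constants in $\lesssim$ depend only on $(N,V)$ and on any subscripts. The letters $R,R',T,T'$ denote powers of $2$ in Sections 3--5, and sums over $R$ are dyadic. We put $\omega(x)=\min\{x^{3/4},x^{-1/4}\}$ for $x>0$.

\section{Preliminary Results}

\paragraph{Transport along light rays} Let $u=t-r$, $v=t+r$, $L=\partial_t+\partial_r$, $\Lb=\partial_t-\partial_r$ and $m=\langle\psi_t,\psi_r\rangle$. With $q=e-2V/r^2$, equation (WM) gives
\begin{equation}\label{cons}
 \partial_t(re)=\partial_r(rm),\qquad \partial_t(rm)=\partial_r(rq)-e+|\psi_r|^2 .
\end{equation}
If $Y$ is a Killing field with $YV=0$, it also gives
\begin{equation}\label{noether}
 \partial_t\big(r\langle Y,\psi_t\rangle\big)=\partial_r\big(r\langle Y,\psi_r\rangle\big).
\end{equation}
For regular solutions these identities produce no boundary terms on the axis. Set
\[
 a=r(e+m)=\frac r2|L\psi|^2+\frac Vr,\qquad b=r(e-m)=\frac r2|\Lb\psi|^2+\frac Vr .
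\]
The \emph{flux} through a null segment is $\int a\,dr$ if $u$ is constant on it, and $\int b\,dr$ if $v$ is constant. By \eqref{cons} it is a difference of two energies $E(t;0,r)$, so it is bounded by the energy. Also, the energy of an interval whose ends move inward at unit speed decreases exactly by the flux through the two sides.

Equation (WM) can be written as
\begin{equation}\label{trans}
\begin{aligned}
 D_L(r^{1/2}\Lb\psi)&=\tfrac12r^{-1/2}L\psi-r^{-3/2}\nabla V,\\
 D_{\Lb}(r^{1/2}L\psi)&=-\tfrac12r^{-1/2}\Lb\psi-r^{-3/2}\nabla V .
\end{aligned}
\end{equation}
In $\R^d$ we have $LB=D_LB+\mathrm{II}(L\psi,B)$ for a tangent field $B$, where $\mathrm{II}$ is the second fundamental form. By (A1), $V\simeq\mathrm{dist}(\cdot,\Z)^2$ and $|\nabla V|\lesssim\sqrt V$. Hence $|Lb|+|\Lb a|\lesssim\sqrt{ab}/r$, and so
\begin{equation}\label{trans2}
 |L\sqrt b|\lesssim\sqrt a/r,\qquad|\Lb\sqrt a|\lesssim\sqrt b/r .
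\end{equation}

\begin{lemma}\label{goursat}
Let $\delta,U>0$ and $v_1\geq u_0+U+2\delta$. Consider a solution on
\[
 \mathcal R=\{u_0\leq u\leq u_0+U,\ r\geq\delta,\ v\leq v_1\},
\]
and let $F$ be the sum of its fluxes through the sides $u=u_0$ and $v=v_1$. Then the energy on every segment of constant time in $\mathcal R$ is $\lesssim_{U/\delta}F$.
\end{lemma}
\begin{proof}
Use $(u,v)$ as variables, and let $h(u)^2=\int_{u+2\delta}^{v_1}a(u,v)\,dv$. By \eqref{trans2} and Cauchy-Schwarz,
\begin{align*}
 \sqrt b(u,v)&\leq\sqrt b(u,v_1)+C\delta^{-1/2}h(u),\\
 \sqrt a(u,v)&\leq\sqrt a(u_0,v)+C\int_{u_0}^u\frac{\sqrt b}{r}(u',v)\,du' .
\end{align*}
Insert the first bound into the second and take the $L^2$ norm in $v$:
\[
 h(u)\leq h(u_0)+C\int_{u_0}^u\big(\delta^{-1/2}\sqrt b(u',v_1)+\delta^{-1}h(u')\big)du' .
\]
Gronwall's inequality gives $h^2\lesssim_{U/\delta}F$. The two pointwise bounds then control $\int(a+b)\,dr=2\int e\,r\,dr$ on the segment, whose length is at most $U$.
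\end{proof}

\paragraph{A localized monotonicity formula} Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1/2]$ and $\chi=0$ on $[3/4,\infty)$. Given $T\geq0$, put
\[
 \tau=t+T,\qquad y=r/\tau,\qquad\rho=\sqrt{\tau^2-r^2},\qquad S\psi=\tau\psi_t+r\psi_r,
\]
and define
\begin{align*}
 \Phi(\tau)&=\int_0^\infty\chi(y)\Big[\Big(1-\frac\tau\rho\Big)e-\frac r\rho\,m\Big]r\,dr,\\
 \D(R)&=\int_R^{2R}\!\!\int_0^\infty\chi(y)\frac{|S\psi|^2}{\rho^3}\,r\,dr\,d\tau,\\
 \F(R)&=\int_R^{2R}\!\!\int_0^\infty|\chi'(y)|\Big[m+ye-\frac{\langle S\psi,r\psi_t+\tau\psi_r\rangle}{\tau\rho}\Big]r\,dr\,\frac{d\tau}\tau .
\end{align*}
These quantities are invariant under simultaneous scaling of $t,r,T,R$.

\begin{lemma}\label{virial}
For a regular solution, $\Phi(2R)-\Phi(R)=\D(R)+\F(R)$.
\end{lemma}
\begin{proof}
A direct computation from \eqref{cons} gives
\[
 \partial_t\Big[\frac r\rho(\tau e+rm)\Big]-\partial_r\Big[\frac r\rho(\tau m+rq)\Big]=-\frac{r|S\psi|^2}{\rho^3}.
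\]
Subtract this from the first identity in \eqref{cons}, multiply by $\chi(y)$ and integrate. The terms containing $\chi'$ add up to $\F(R)$, because
\[
 y(\tau e+rm)+\tau m+rq=\tau^{-1}\langle S\psi,r\psi_t+\tau\psi_r\rangle .\qedhere
\]
\end{proof}

\begin{lemma}\label{bubble}
Every bubble has energy at least $\eps_1=\eps_1(N,V)>0$, and has limits $Q(0),Q(\infty)\in\Z$.
\end{lemma}
\begin{proof}
In the variable $x=\log r$ the equation is $D_x\dot Q=\nabla V$. The constant $\frac12|\dot Q|^2-V$ vanishes, since the energy is finite. So the energy is $2\int V\,dx$, and $|\dot V|\lesssim V$. In particular $V\to0$ at both ends. By (A1) there are $c,\delta_0>0$ such that
\[
 \ddot V=|\nabla V|^2+\mathrm{Hess}\,V(\dot Q,\dot Q)\geq cV\qquad\text{where }V\leq\delta_0 .
\]
Hence $\max V>\delta_0$, which bounds the energy from below. The same inequality makes $V$, and with it $|\dot Q|$, decay exponentially at both ends.
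\end{proof}

\section{The Characteristic Numbers}

Let $A\geq3$ be a constant depending only on $(N,V)$; it will be fixed in Lemma \ref{sign}. We work in the sector
\[
 \Gamma=\{r>0,\ |t|\leq Ar\},
\]
which is preserved when $v$ increases or $u$ decreases.

At a vacuum, (WM) linearizes to scalar equations $w_{tt}-w_{rr}-w_r/r+k^2w/r^2=0$. Put $W=r^{1/2}w$ and $\nu=k^2-\frac14$. Absence of incoming and outgoing radiation means that
\begin{equation}\label{nonrad}
\begin{aligned}
 \Lb W(t,r)&=\nu\int_r^\infty W(t-r+r',r')\frac{dr'}{r'^2},\\
 LW(t,r)&=-\nu\int_r^\infty W(t+r-r',r')\frac{dr'}{r'^2}.
\end{aligned}
\end{equation}
Let $P_k$ be the Chebyshev polynomial, $P_k(\cos\vartheta)=\cos k\vartheta$. Then $P_k(t/r)$ solves the linearized equation, and
\begin{equation}\label{pell}
 (1-z^2)P_k'(z)^2+k^2P_k(z)^2=k^2 .
\end{equation}

\begin{proposition}\label{liouville}
Let $k\geq0$ be an integer. Suppose that $w\in C^1(\Gamma)$ satisfies \eqref{nonrad} and $|w|\leq C/\omega(r)$. Then $w=c\,P_k(t/r)$ if $k\geq1$, and $w=c+\beta\log r$ if $k=0$, for some constants $c,\beta$.
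\end{proposition}
\begin{proof}
Fix $r_0>0$ and work in $r\geq r_0$. If $W=O(r^s)$ with $s<1$, then \eqref{nonrad} shows that its first derivatives are $O(r^{s-1})$. Differentiating under the integral, we see that $W_t$ is $C^1$ and again satisfies \eqref{nonrad}. By induction, $W_j=\partial_t^jW$ satisfies \eqref{nonrad} and is $O(r^{-s_j})$, where $s_j=j-\frac34$.

For $j\geq1$ let $M_j=\sup r^{s_j}|W_j|$. Then $|\partial_rW_j|\leq|\nu|M_jr^{-s_j-1}/(s_j+1)$. Integrating from $r=\infty$ at fixed $t$ gives
\[
 M_j\leq\frac{|\nu|}{s_j(s_j+1)}M_j .
\]
So $W_j=0$ for some $j$ independent of $r_0$, and $w$ is a polynomial in $t$.

Write $w=\sum_{j\leq n}t^jp_j(r)$ with $p_n\neq0$. The bound on $w$ for $|t|\leq r$ gives
\[
 r^n|p_n(r)|\leq C'\max\{r^{-3/4},r^{1/4}\}\qquad\text{for all }r>0 .
\]
The leading coefficient solves $p_n''+p_n'/r=k^2p_n/r^2$. If $k=0$, it is a combination of $1$ and $\log r$, which forces $n=0$. If $k\geq1$, it is a combination of $r^k$ and $r^{-k}$, which forces $n=k$ and $p_n=c'r^{-k}$. Subtracting a multiple of $P_k(t/r)$ leaves a polynomial solution of lower degree with the same bound, and this must vanish.
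\end{proof}

\paragraph{Size at each scale} Until the end of Section 4, $\psi$ is a regular solution on $[-A-2,A+2]\times(0,1]$ with $E(t;0,1)\leq E_0$. We measure its radiation on the line $r=1$ by
\[
 \gamma(s)=e(s+1,1)^{1/2}+e(s-1,1)^{1/2}\quad\text{for }|s|\leq A+1,
\]
with $\gamma(s)=0$ otherwise. For $R\leq1$ let $\Omega_R=\Gamma\cap\{R/2\leq r\leq R\}$, and define
\begin{align*}
 \ell(R)&=\sup_{\Omega_R}\sqrt{V(\psi)}+\sup\big\{\text{length of }\psi(I):\ I\subset\Omega_R\text{ a null segment}\big\},\\
 \bl(R)&=\sup_{R'\leq1}\omega(R'/R)\,\ell(R'),\\
 \sigma(R)^2&=\int\gamma(s)^2\min\{|s|/R,\,R/|s|\}^{1/4}\,ds .
\end{align*}
Here length means the length of the parametrized curve. The flux bound gives $\ell\lesssim_{E_0}1$. Since $\omega(x_1x_2)\geq\omega(x_1)\omega(x_2)$, we have
\begin{equation}\label{slow}
 \ell(R')\leq\bl(R')\leq\frac{\bl(R)}{\omega(R'/R)},\qquad\sum_R\sigma(R)^2\lesssim\|\gamma\|_{L^2}^2 .
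\end{equation}

Integrating \eqref{trans2} outward to $r=1$ gives, for $|t|\leq A$,
\[
 \sqrt b(t,r)\lesssim\gamma(t-r)+\int_r^1\sqrt a(t-r+r',r')\frac{dr'}{r'},
\]
and a mirror bound for $\sqrt a$. Estimating the integral by the flux, we get
\begin{equation}\label{crude}
 \sqrt b\lesssim\gamma(t-r)+\sqrt{E_0/r},\qquad\sqrt a\lesssim\gamma(t+r)+\sqrt{E_0/r}.
\end{equation}
A ray starting in $\Omega_R$ stays in $\Gamma$, and the integral is then $\lesssim\sum_{R'\geq R}R'^{-1/2}\ell(R')$. Therefore on $\Omega_R$
\begin{equation}\label{fine}
 \sqrt b\lesssim\gamma(t-r)+r^{-1/2}\bl(R),\qquad\sqrt a\lesssim\gamma(t+r)+r^{-1/2}\bl(R).
\end{equation}

\begin{lemma}\label{linearize}
Let $\psi_n$ be such solutions and let $R_n\to0$. Assume that $0<\eps_n:=\bl_n(R_n)\to0$ and $\sigma_n(R_n)/\eps_n\to0$. Along a subsequence there are vacua $p_n\to p$ such that
\[
 w_n=\frac{\psi_n(R_nt,R_nr)-p_n}{\eps_n}\longrightarrow w=c_0+\beta\log r+\sum_{k\geq1}c_kP_k(t/r)
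\]
locally uniformly on $\Gamma$. Here $c_k\in\ker(H_p-k^2)$ and $\beta\in\ker H_p$. The first derivatives converge in $L^2_{loc}(\Gamma\setminus\{|t|=r\})$. For each $R$ we have $\ell_n(R_nR)/\eps_n\to\ell_w$, where $\ell_w$ does not depend on $R$ and
\[
 \ell_w^2\lesssim|\beta|^2+\sum_{k\geq1}|c_k|^2 .
\]
\end{lemma}

We call the coordinates of $\beta$ and of $c_k$, $k\geq1$, the \emph{characteristic numbers} of the limit.

\begin{proof}
Let $\hat\gamma_n(s)=R_n^{1/2}\gamma_n(R_ns)/\eps_n$. The hypothesis on $\sigma_n$ gives $\hat\gamma_n\to0$ in $L^2_{loc}(\R\setminus\{0\})$ and, by Cauchy-Schwarz, in $L^1_{loc}(\R)$. By \eqref{slow} and \eqref{fine},
\begin{equation}\label{wbound}
 r^{1/2}|\Lb w_n|\lesssim\hat\gamma_n(t-r)+\frac{r^{-1/2}}{\omega(r)},\qquad r^{1/2}|Lw_n|\lesssim\hat\gamma_n(t+r)+\frac{r^{-1/2}}{\omega(r)} .
\end{equation}
Let $p_n$ be a vacuum nearest to $\psi_n(0,R_n)$, so that $w_n(0,1)$ is bounded. Nearby points of $\Gamma$ are joined inside $\Gamma$ by short null segments. Hence \eqref{wbound} and Arzel\`a-Ascoli give a locally uniform limit $w$, with values in $T_pN$ and $|w|\lesssim1/\omega(r)$. Moreover $\nabla V/\eps_n\to H_pw$ and $V/\eps_n^2\to\frac12\langle H_pw,w\rangle$.

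Integrate the first equation in \eqref{trans} along the outgoing ray from $(t,r)$ to a large radius $M$. By \eqref{wbound},
\begin{align*}
 r^{1/2}\Lb w_n={}&-\int_r^M\Big[\frac{Lw_n}{2r'^{1/2}}-\frac{\nabla V}{\eps_nr'^{3/2}}+\eps_n\mathrm{II}(Lw_n,r'^{1/2}\Lb w_n)\Big]dr'\\
 &+O\big(\hat\gamma_n(t-r)+M^{-1/4}\big).
\end{align*}
For fixed $M$, the term with $\mathrm{II}$ contributes $o(1)(1+\hat\gamma_n(t-r))$, again by \eqref{wbound}. After an integration by parts in the first term, the rest of the integral converges locally uniformly. Let $n\to\infty$ and then $M\to\infty$, and treat $Lw_n$ in the same way. We find that $w$ is $C^1$, that its component in $\ker(H_p-k^2)$ satisfies \eqref{nonrad}, and that, locally uniformly,
\[
 |\Lb(w_n-w)|\lesssim o(1)+\hat\gamma_n(t-r),\qquad|L(w_n-w)|\lesssim o(1)+\hat\gamma_n(t+r).
\]
This gives the convergence of the derivatives and of the lengths of null segments. Proposition \ref{liouville} gives the form of $w$. Finally, scaling changes $w$ only by a constant in $\ker H_p$, so $\ell_w$ does not depend on $R$.
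\end{proof}

\section{The Energy of a Neck}

We first show that the cutoff term $\F$ is positive, up to errors that can be absorbed.

\begin{lemma}\label{sign}
One can choose $A\geq3$ and $c_*>0$, depending only on $(N,V)$, with the following property. For every $\eta>0$ there is $\eps\in(0,1/100)$ such that, whenever $T\leq\eps R$, $R\leq\eps$ and $\bl(R)\leq\eps$,
\[
 \F(R)+\tfrac12\D(R)\geq c_*\ell(R)^2-\eta\,\bl(R)^2-\eps^{-1}\sigma(R)^2 .
\]
\end{lemma}
\begin{proof}
The integrand of $\F(R)$ is supported in $\Gamma$, in a set where $r\simeq|t\pm r|\simeq R$. So \eqref{fine} gives $|\F(R)|\lesssim\bl(R)^2+\sigma(R)^2$.

Suppose that the inequality fails for a fixed $\eta$ and $\eps=1/n$, with data $\psi_n,T_n,R_n$. Then $\eps_n=\bl_n(R_n)>0$ and $\sigma_n(R_n)=o(\eps_n)$, so Lemma \ref{linearize} applies. Rescale so that $R_n$ becomes $1$; then $T_n\to0$. It suffices to show
\begin{equation}\label{goal}
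 \liminf_{n\to\infty}\frac{\F_n+\frac12\D_n}{\eps_n^2}\geq|\beta|^2+\frac{\log2}2\sum_{k\geq1}k^2|c_k|^2 .
\end{equation}
Indeed, for a suitable $c_*$ the right side is at least $c_*\ell_w^2$, while the failure bounds the left side by $c_*\ell_w^2-\eta$.

\emph{The cutoff term.} The quotient $\F_n/\eps_n^2$ tends to the same expression evaluated on $w$, with $T=0$ and with potential $\frac12\langle H_pw,w\rangle$. This expression splits over the eigenspaces of $H_p$. For the component $c_kP_k(z)$, $z=t/r$, the field $Sw$ vanishes, and \eqref{pell} gives
\[
 tr\,(m+ye)=\tfrac12|c_k|^2\big[(1-z^2)P_k'^2+k^2P_k^2\big]=\tfrac12k^2|c_k|^2 .
\]
Since $\int|\chi'(r/t)|\,dr=t$, this component contributes $\frac{\log2}2k^2|c_k|^2$. For the component $c_0+\beta\log r$, the bracket in $\F$ multiplied by $r$ equals $|\beta|^2(\frac1{2t}-\frac1\rho)$. This is at least $-1.1|\beta|^2/t$ when $y\leq3/4$. Hence
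\begin{equation}\label{Flim}
 \lim_{n\to\infty}\frac{\F_n}{\eps_n^2}\geq\frac{\log2}2\sum_{k\geq1}k^2|c_k|^2-|\beta|^2 .
\end{equation}

\emph{The logarithmic term.} Suppose that $\beta\neq0$. By (A2) there is a Killing field $Y$ with $YV=0$ and $Y(p)=\beta/|\beta|$. Such fields form a finite dimensional space and $\Z$ is compact, so we may take $\sup|Y|\leq C(N,V)$.

Let $\chi_A(y)=\chi(Ay/2)$, and fix $h\in C_c^\infty((1,3/2))$ with $\int h=1$. The function $h(\rho)\chi_A(y)$ is supported where $1\leq\tau\leq2$ and $y\leq3/(2A)\leq1/2$. Testing \eqref{noether} against it gives
\[
 \iint\chi_A(y)h'(\rho)\frac{\langle Y,S\psi_n\rangle}\rho\,r\,dr\,d\tau=\iint h(\rho)\chi_A'(y)\,\langle Y,y\,\partial_t\psi_n+\partial_r\psi_n\rangle\,y\,dr\,d\tau .
\]
By Cauchy-Schwarz, the left side is at most $C_1A^{-1}\D_n^{1/2}$ in absolute value, with $C_1$ independent of $A$. The integrand on the right is supported in $\Gamma\cap\{y\leq1/2\}$, and $\langle Y(p),w\rangle=|\beta|\log r+\text{const}$. So the right side divided by $\eps_n$ tends to
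\[
 |\beta|\int\frac{\chi_A'(y)}{\sqrt{1-y^2}}\,dy\leq-|\beta| .
\]
Fix $A=\max\{3,2C_1\}$. Then $\liminf\D_n/\eps_n^2\geq4|\beta|^2$, which together with \eqref{Flim} proves \eqref{goal}.
\end{proof}

Write $\D^+(T)$ for $\D(T)$ computed with the shift $T$, and $\D^-(T)$ for the same quantity for the reversed solution $\psi(-t,r)$. Put
\[
 \Theta(R)=\sup_{|t|\leq R}\int_0^R\frac rR\,e(t,r)\,r\,dr .
\]
The quantities $\ell,\bl,\sigma,\Theta$ are unchanged by time reversal.

\begin{proposition}\label{neck}
There is $\eps_0>0$ such that the following holds. If $T<T'\leq\eps_0$ and $\bl(R)\leq\eps_0$ for all $T\leq R\leq T'$, then
\[
 E(0;T,T')+\sum_{T\leq R\leq T'}\bl(R)^2+\D^+(T)+\D^-(T)\lesssim\mathcal B,
\]
where $\mathcal B=\bl(T)^2+\bl(T')^2+\Theta(T')+\|\gamma\|_{L^2}^2$.
\end{proposition}
\begin{proof}
Let $\Sigma=\sum_{T\leq R\leq T'}\bl(R)^2$. For $R$ in this range, the scales $R'<T$ contribute at most $(T/R)^{3/4}\bl(T)$ to $\bl(R)$. The scales $R'\geq T'$ contribute at most $(R/T')^{1/4}\bl(T')$. Since $\omega^2$ is summable over dyadic numbers,
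\[
 \Sigma\leq C_2\Big(\sum_{T\leq R<T'}\ell(R)^2+\mathcal B\Big).
\]
Take $\eta=c_*/(2C_2)$ in Lemma \ref{sign}, and let $\eps_0$ be the resulting $\eps$. That lemma applies when $T/\eps_0\leq R<T'$. For the boundedly many remaining $R$, \eqref{slow} and \eqref{fine} give $|\F(R)|+\ell(R)^2\lesssim\mathcal B$. Summing Lemma \ref{virial} over $T\leq R<T'$ and using \eqref{slow}, we obtain
\[
 \Phi(T')-\Phi(T)\geq\tfrac12\D^+(T)+\eta\Sigma-C\mathcal B .
\]
Clearly $|\Phi(T')|\lesssim\Theta(T')$.

Now add the same inequality for the reversed solution, whose functional we call $\Phi^-$. The value $\tau=T$ corresponds to $t=0$, and there the two terms containing $m$ cancel. Thus, by \eqref{fine} and \eqref{slow},
\begin{align*}
 |\Phi(T)+\Phi^-(T)|&\lesssim\int_0^T\frac{r^2}{T^2}\,e(0,r)\,r\,dr\\
 &\lesssim\sum_{R\leq T}\Big(\frac RT\Big)^{2-\frac32}\bl(T)^2+\|\gamma\|_{L^2}^2\lesssim\mathcal B .
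\end{align*}
This bounds $\Sigma$ and $\D^\pm(T)$. Finally, $E(0;T,T')\lesssim\Sigma+\|\gamma\|_{L^2}^2$ by \eqref{fine}.
\end{proof}

\section{Dynamics of blow-up limits}

Let $\psi_n$ be as in Theorem \ref{local}. By averaging, there are radii $r_n\in[\frac1{2(A+2)},\frac1{A+2}]$ with $\int_{-1}^1e_n(t,r_n)\,dt\to0$. After rescaling by $r_n$, the solutions $\psi_n$ are in the setting of Section 3, and
\[
 \|\gamma_n\|_{L^2}\to0 .
\]
The region discarded carries energy $o(1)$ at time $0$. For dyadic scales $\lambda_n\to0$ put $\tilde\psi_n(t,r)=\psi_n(\lambda_nt,\lambda_nr)$.

\begin{lemma}\label{limit}
Along a subsequence, $\tilde\psi_n$ converges locally uniformly on $\R\times(0,\infty)$ to a $C^1$ weak solution $\psi$ with energy at most $E_0$. Moreover, $\dd\tilde\psi_n(t)\to\dd\psi(t)$ in $L^2_{loc}(0,\infty)$, locally uniformly in $t$. For every $R$, the numbers $\ell_n,\bl_n,\Theta_n$ at the scale $\lambda_nR$ converge to $\ell,\bl,\Theta$ of $\psi$ at the scale $R$.
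\end{lemma}

We call $\psi$ a \emph{blow-up limit}. For it, the supremum defining $\bl$ runs over all dyadic $R'$.

\begin{proof}
The flux bound makes $\tilde\psi_n$ locally uniformly H\"older continuous along null lines, so a subsequence converges locally uniformly. Let $\tilde\gamma_n(s)=\lambda_n^{1/2}\gamma_n(\lambda_ns)$, which tends to $0$ in $L^2$.

Put $B_n=r^{1/2}\Lb\tilde\psi_n$. On each outgoing ray, let $B_n^M$ solve the first equation in \eqref{trans}, with the same right side, but with zero data at $r=M$. Then $B_n-B_n^M$ is parallel along the ray. So \eqref{crude} gives
\[
 |B_n-B_n^M|\lesssim_{E_0}\tilde\gamma_n(t-r)+M^{-1/2},\qquad|B_n^M-B_n^{M'}|\lesssim_{E_0}M^{-1/2}\quad(M'>M).
\]
In $\R^d$, the field $B_n^M$ solves a linear ODE. Along any convergent sequence of rays, the coefficients of this ODE converge weakly in $L^2$. Therefore $B_n^M$ converges locally uniformly to a continuous limit. Let $M\to\infty$, and argue in the same way for $L$. We obtain $\psi\in C^1$ and, locally uniformly,
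\[
 |\Lb(\tilde\psi_n-\psi)|\lesssim o(1)+\tilde\gamma_n(t-r),\qquad|L(\tilde\psi_n-\psi)|\lesssim o(1)+\tilde\gamma_n(t+r).
\]
This gives the $L^2$ convergence, the equation, and the convergence of $\ell_n$. Then $\bl_n$ converges because $\ell_n$ is uniformly bounded. Also $\Theta_n$ converges, because the region $r\leq\delta$ contributes at most $E_0\delta/R$.
\end{proof}

\begin{lemma}\label{vanish}
A blow-up limit with zero energy at $t=0$ is a constant vacuum.
\end{lemma}
\begin{proof}
Apply Lemma \ref{goursat} to $\tilde\psi_n$ with $u_0=-\delta$ and $v_1=M\gg U+\delta$. The flux through $u=-\delta$ is at most $\tilde E_n(0;\delta,M)$, which tends to $0$. By \eqref{crude}, the flux through $v=M$ is $\lesssim o(1)+E_0U/M$. Let $n\to\infty$, then $M\to\infty$. As $\delta$ and $U$ are arbitrary, $e=0$ for $t\geq r$. For $0\leq t<r$ this follows from the energy inequality. Negative times are symmetric.
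\end{proof}

\begin{proposition}\label{static}
Every blow-up limit is static. It is therefore a bubble or a constant vacuum.
\end{proposition}
\begin{proof}
Let $\psi$ be the limit along $\lambda_n$. Below, quantities without an index $n$ refer to $\psi$.

\emph{Step 1: $\bl(R)+\Theta(R)\to0$ as $R\to\infty$.} Let $R_j\to\infty$. Choose $n_j$ so large that $\lambda_{n_j}R_j\to0$, that $\bl$ and $\Theta$ at the scale $R_j$ are approximated within $1/j$, and that the same is true of $E(0;R_j/j,jR_j)$. This last energy tends to $0$ on every interval $(R_j/M,MR_j)$ with $M$ fixed, since $\psi$ has finite energy; we let the approximation hold for all integers $M\leq j$. So any blow-up limit along $\lambda_{n_j}R_j$ has zero energy at $t=0$. Lemmas \ref{vanish} and \ref{limit} give the claim.

\emph{Step 2: summability.} Let $T$ be large. Apply Proposition \ref{neck} to $\psi_n$ between the scales $\lambda_nT$ and $\lambda_nT'$. Let $n\to\infty$ and then $T'\to\infty$. By Step 1 and Fatou's lemma,
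\begin{equation}\label{tail}
 \sum_{R\geq T}\bl(R)^2+\D^+(T)+\D^-(T)\lesssim\bl(T)^2 .
\end{equation}

\emph{Step 3: $\ell(R)\leq\frac12\bl(R)$ for all large $R$.} Suppose that this fails along $R_j\to\infty$. Then $\bl(R_j)>0$. Choose $n_j$ so large that $\lambda_{n_j}R_j\to0$ and $\|\gamma_{n_j}\|_{L^2}\leq\bl(R_j)/j$. Require also that $\ell$ and $\bl$ at the scales $R_jR$, $1\leq R\leq j$, are approximated within $\bl(R_j)/j$.

Lemma \ref{linearize} now applies at the scales $\lambda_{n_j}R_j$. It shows that $\ell(R_jR)/\bl(R_j)\to\ell_w$ for every $R\geq1$, with $\ell_w$ independent of $R$. Taking $R=1$ gives $\ell_w\geq1/2$. But \eqref{tail} gives $\sum_{R\geq1}\ell_w^2<\infty$, a contradiction.

\emph{Step 4: conclusion.} Let Step 3 hold for $R\geq R_0$. By \eqref{slow}, the scales $R'\geq R_0$ contribute at most $\frac12\bl(R)$ to the supremum defining $\bl(R)$. So only the scales $R'<R_0$ matter, and
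\[
 \bl(R)\lesssim_{E_0}(R_0/R)^{3/4}\qquad(R\geq R_0).
\]
Let $\mathcal K\subset\{t>0,\ r>0\}$ be compact. For large $T$, \eqref{tail} yields
\[
 \iint_{\mathcal K}\Big|\Big(1+\frac tT\Big)\psi_t+\frac rT\psi_r\Big|^2r\,dr\,dt\lesssim T\,\D^+(T)\lesssim_{E_0,R_0}T^{-1/2}.
\]
Letting $T\to\infty$, we get $\psi_t=0$ for $t>0$. The bound on $\D^-$ gives the same for $t<0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Call two sequences of scales separated if their ratio tends to $0$ or $\infty$. Let $J$ be the largest number of mutually separated sequences $\lambda_n^j\to0$ whose blow-up limits, along a common subsequence, are bubbles $Q_j$. By Lemma \ref{bubble}, $J\leq E_0/\eps_1$. Pass to that subsequence and order the scales increasingly.

Let $R_n\to0$ be separated from all the $\lambda_n^j$. By maximality and Proposition \ref{static}, every blow-up limit along $R_n$ is a constant vacuum. Hence
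\begin{equation}\label{small}
 \bl_n(R_n)+\Theta_n(R_n)\to0 .
\end{equation}

Choose dyadic $M_n\to\infty$ so slowly that three conditions hold. The intervals $[\lambda_n^j/M_n,M_n\lambda_n^j]$ and $[1/M_n,1]$ are far apart. On the $j$th interval, $\dd\psi_n(0)-\dd[Q_j(\cdot/\lambda_n^j)]\to0$ in $L^2(r\,dr)$. Finally, $E_n(0;1/M_n,1)\to0$. Choose also $T_n^0$ below all these intervals, so small that $E_n(0;0,T_n^0)\to0$.

What remains of $(T_n^0,1)$ consists of $J+1$ necks $[T_n,T_n']$. By \eqref{small}, $\bl_n+\Theta_n\to0$ uniformly on each neck. Proposition \ref{neck} then gives $E_n(0;T_n,T_n')\to0$. The energy of $Q_j(\cdot/\lambda_n^j)$ outside the $j$th interval also tends to $0$, so \eqref{resolve} follows. Since $V(\psi_n)\to0$ uniformly on each neck, $\psi_n$ stays near a single component of $\Z$ there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(a) We first show that, for every $\delta>0$,
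\begin{equation}\label{selfsim}
 E\big(t;\delta(T_+-t),T_+-t\big)\to0\qquad\text{as }t\to T_+ .
\end{equation}
Reverse and translate time, so that the solution is defined for small $t>0$. The flux through $u=0$ is finite. Fix a small $v_1>0$ and apply Lemma \ref{goursat} with $u_0=0$, $U=t$ and radius $\delta t$. The flux through $\{v=v_1,\ 0\leq u\leq t\}$ tends to $0$ with $t$. Hence
\[
 \limsup_{t\to0}E(t;\delta t,t)\lesssim_\delta\int_0^{v_1}a(0,v)\,dv,
\]
where $a$ is written as a function of $(u,v)$. Letting $v_1\to0$ proves \eqref{selfsim}.

Return to the original time, and put $\mu_n=(T_+-t_n)/2$. By \eqref{selfsim}, Theorem \ref{local} applies to $\psi(t_n+\mu_nt,\mu_nr)$, and the interval $(\mu_n,2\mu_n)$ carries energy $o(1)$. This proves the resolution.

By \eqref{trans2} and the flux bound, $a$ and $b$ are bounded up to time $T_+$ on compact subsets of $r>0$. Then \eqref{trans} shows that $r^{1/2}\Lb\psi$ and $r^{1/2}L\psi$ are Lipschitz along their respective rays. So $\dd\psi(t)$ converges locally uniformly on $(0,\infty)$ to some $\dd^*\in L^2(r\,dr)$. The energy at large $r$ is uniformly small, by the energy inequality. Near the axis, that inequality gives, for $t<t'<T_+$ and $s>0$,
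\[
 E(t;T_+-t+s,\delta)\leq E(t';T_+-t'+s,\delta+t'-t).
\]
Let $t'\to T_+$ and then $s\to0$. We get $E(t;T_+-t,\delta)\leq\frac12\int_0^{2\delta}|\dd^*|^2r\,dr$ for $t$ close to $T_+$. This completes (a).

(b) By \eqref{trans2} and the flux bound, $\sqrt b$ converges along outgoing rays to a function $g(u)$, locally uniformly in $u$. By Fatou's lemma, $g\in L^2(\R)$. Apply Lemma \ref{goursat} with a fixed $u_0>0$, with $U=t$ and radius $\delta t$, and let $v_1\to\infty$. The flux through $\{u=u_0,\ r\geq\delta t\}$ tends to $0$ as $t\to\infty$. Therefore
\begin{equation}\label{inner}
 \limsup_{t\to\infty}E(t;\delta t,t-u_0)\lesssim_\delta\int_{u_0}^\infty g^2\,du .
\end{equation}
In particular $E(t;\delta t,t/2)\to0$. Theorem \ref{local}, applied to $\psi(t_n+t_nt/4,\,t_nr/4)$, gives the resolution.

For the radiation, we claim that there is $p\in\Z$ such that, along every outgoing ray, $\psi\to p$ and $\int^\infty|\psi-p|^2\,dr/r<\infty$. By the flux bound, the values of $\psi$ on two fixed outgoing rays differ by $O(r^{-1/2})$. This proves the claim when the data are a vacuum at rest for large $r$. Suppose instead that $\Z$ is finite. Along a ray, $V/r\leq a$ and $|LV|\lesssim a$ are integrable, so $V\to0$. Thus $\psi$ tends to a vacuum $p$, the same for all rays, and eventually $|\psi-p|^2\lesssim V$. The claim follows.

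Let $B=r^{1/2}\Lb\psi$, and let $\pi$ be the orthogonal projection onto $T_pN$. Since $\mathrm{II}$ is normal to $N$, \eqref{trans} gives
\[
 |L(\pi B)|\lesssim\sqrt a/r+|\psi-p|\,|L\psi|\,|B| .
\]
Along each ray $B$ is bounded, so the right side is integrable by Cauchy-Schwarz. Hence $B\to2G(u)$ for some $G(u)\in T_pN$, with $2|G|^2=g^2$. By dominated convergence, this holds in $L^2(|u|\leq u_0)$ as $t\to\infty$.

Next, integrate \eqref{trans2} along incoming rays, starting from $u=-u_0$. This gives
\[
 \int_{|t-r|\leq u_0}a(t,r)\,dr\lesssim\int_{2t-u_0}^{2t+u_0}a(-u_0,v)\,dv+O(t^{-2})\longrightarrow0 ,
\]
where on the right $a$ is a function of $(u,v)$. So $r^{1/2}\dd\psi-(G,-G,0)(t-r)\to0$ in $L^2(|t-r|\leq u_0)$. The energy in $r>t+u_0$ is at most $E(0;u_0,\infty)$, and the energy in $t/2<r<t-u_0$ is controlled by \eqref{inner}. Letting $u_0\to\infty$ completes (b).

(c) Here $g=0$ in both time directions. Apply Lemma \ref{goursat} with $u_0=-\delta n$, $U=2n$ and radius $\delta n$, and let $v_1\to\infty$. Together with the energy inequality, this gives
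\[
 \sup_{|t|\leq n}E(t;\delta n,n)\lesssim_\delta E(0;\delta n,\infty)\to0 .
\]
So $\psi_n=\psi(nt,nr)$ satisfies the hypotheses of Theorem \ref{local}. A dilate of $\psi$ is a blow-up limit of this sequence, and Proposition \ref{static} shows that it is static.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sphere}]
Here $\Z$ consists of the two poles. For a bubble, $r\langle K,Q_r\rangle$ is constant by \eqref{noether}, and it tends to $0$ at both ends. So $Q$ lies on a meridian. The relation $r^2|Q_r|^2=2V$ then shows that $Q$ is a dilate of some $Q_\theta^\pm$, with energy $2k$.

By Theorem \ref{main} and conservation of energy, $E(t;0,\mu(t))$ has a limit. By \eqref{resolve} this limit is $2kJ$, so $J$ does not depend on the sequence of times. The pole $\psi(t,0)$ is independent of $t$. It equals $Q_1(0)$, because \eqref{small} holds at all scales far below $\lambda_n^1$. The relations $Q_j(\infty)=Q_{j+1}(0)$ then fix the signs.

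For each $t$, minimize over the parameters the sum of the integral in the corollary and of the ratios $\lambda_j/\lambda_{j+1}$, where $\lambda_{J+1}=\mu(t)$. By Theorem \ref{main}, every sequence $t_n\to T_+$ has a subsequence along which this infimum tends to $0$. So it tends to $0$ as $t\to T_+$, and almost minimizing parameters have the required properties.
\end{proof}

\end{document}
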